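# Tolerant Isomorphism Testing of Totally Asymmetric Boolean Functions via Rigid Polynomial Systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every large $n$ we construct a Boolean function $f$ of $n$ variables that each non-identity permutation of the variables changes on a constant fraction of inputs, but for which isomorphism can be tested tolerantly with a constant number of queries. For every $\varepsilon>0$, $O(1/\varepsilon)$ non-adaptive queries distinguish functions within distance $c\varepsilon$ of a relabelling of $f$ from functions at distance $\varepsilon$ from all relabellings. Blais, Weinstein and Yoshida conjectured that constant-query isomorphism testing requires approximate symmetry in all but boundedly many variables. We show that even tolerant testing does not require a single approximate symmetry. The function encodes a small system of polynomial equations whose valid solutions form one free orbit of the symmetric group. It can be chosen within any fixed distance of any parity function.

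## 1 Introduction

Some Boolean functions can be recognised, up to the names of their variables, from a handful of values. Majority is unchanged by relabelling, so we can compare it with an unknown function at a few random points. A function of three variables can be recognised without locating those variables (Fischer et al., 2004). Other functions are much harder. A parity of $j$ variables needs $\Omega(\min(j,n-j))$ queries (Blais et al., 2012), and almost every function needs $\Omega(n)$ (Alon et al., 2013).

In general, fix $f:\{0,1\}^n\to\{0,1\}$ and write $f^\pi(x)=f(\pi x)$ for its relabelling by $\pi\in S_n$. Given query access to $g$, we wish to learn about
$$
\operatorname{dist}_{\rm iso}(g,f)=\min_{\pi\in S_n}\ \mathbb P_x\big(g(x)\neq f^\pi(x)\big).
$$
An isomorphism tester distinguishes the value $0$ from values at least $\varepsilon$. A long-standing problem is to determine for which $f$ the number of queries can be independent of $n$.

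The known positive results are explained by symmetry. Blais et al. (2015) and Chakraborty et al. (2012) gave constant-query testers for *partially symmetric* functions, which are invariant under all permutations of all but boundedly many variables. Blais et al. (2015) conjectured that these are essentially the only examples. There are three main kinds of evidence:

- Firstly, the corresponding characterisation holds for dense graphs (Fischer, 2005) and for hypergraphs of bounded arity (Chakraborty et al., 2012).
- Secondly, there are super-constant lower bounds for juntas that depend strongly on many variables (Blais and O'Donnell, 2010).
- Lastly, there is a general obstruction, called *crunching* by Chakraborty et al. (2012). A few queries can hardly tell whether two variables have been identified, although this may move the function a long way.

The conjectured class is stable under small changes to $f$. Ordinary testability need not be, because a tester may depend entirely on a negligible part of its input (Fischer and Fortnow, 2006). The robust form of the problem therefore concerns *tolerant* testers (Parnas et al., 2006), which must also accept when $\operatorname{dist}_{\rm iso}(g,f)\le c\varepsilon$. Blais et al. (2019) studied isomorphism in this model, with bounds in terms of closeness to juntas. Tolerance at every $\varepsilon$ is a severe demand. Any part of $f$ on which the tester relies must have constant measure, and so must itself be verified once $\varepsilon$ is small.

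So the question we answer is the weakest form of the conjecture: "If isomorphism to $f$ is tolerantly testable with a constant number of queries, must $f$ be close to a function with at least one non-trivial symmetry?"

### 1.1 Our Contributions

We show that the answer is no. Theorem 5.3 gives an absolute constant $c>0$ and, for every large $n$, a function $f$ whose $n!$ relabellings are pairwise at distance at least $c$. For every $\varepsilon$, the cases $\operatorname{dist}_{\rm iso}(g,f)\le c\varepsilon$ and $\operatorname{dist}_{\rm iso}(g,f)\ge\varepsilon$ can be distinguished with $O(1/\varepsilon)$ non-adaptive queries. Thus the conjecture fails, and it cannot be repaired by requiring tolerance, by allowing smaller symmetry groups, or by doing both. The asymmetry is a Boolean analogue of the robust self-ordering of Goldreich and Wigderson (2022), in which even a transposition has a constant effect.

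The construction rests on the one thing a tester knows about $\pi x$, its Hamming weight, and uses it twice. The weight serves as an address into a locally testable code whose symbols are low degree polynomials in $x$. It also defeats crunching, because an affine map that preserves weights modulo $8$ must permute the coordinates. The main difficulty is that a tolerant tester can use only about $\sqrt n$ addresses, while it must verify all $n$ variables exactly. We resolve this by compressing arrays of $n$ linear forms into far fewer polynomials of bounded degree, in a way that leaves no freedom in any auxiliary polynomial.

Section 2 collects definitions (in **bold**) and standard facts. Section 3 builds the polynomial system, and section 4 encodes its solutions as Boolean functions. Section 5 presents the tester and the main theorem, and section 6 discusses limitations. The proofs are in the appendix.

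## 2 Background

### 2.1 The Testing Model

We identify $\{0,1\}$ with $\mathbb F_2$ and write $[m]=\{0,\dots,m-1\}$. A point $x=(x_0,\dots,x_{n-1})$ has Hamming weight $|x|$, and $x\wedge y$ is the coordinatewise product. The **distance** between two functions on a finite set is the fraction of points where they differ. Throughout, $n$ is sufficiently large and implied constants are absolute.

A randomised non-adaptive procedure querying a function on a finite set $X$ is **smooth** if it makes $O(1)$ queries and queries each point with probability $O(1/|X|)$. By a union bound, a smooth procedure run with the same randomness on two inputs at distance $\delta$ gives different outputs with probability $O(\delta)$.

### 2.2 Polynomials on the Cube

Let $R$ be the ring of functions $\mathbb F_2^n\to\mathbb F_2$, and let $R_D$ be those of degree at most $D$. Given $x,y_0,\dots,y_D$, write $y_I=\sum_{i\in I}y_i$. The points $x+y_I$ for $I\subseteq[D+1]$ form a **parallelepiped** of dimension $D+1$. We use four standard facts.

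**(F1)** A non-zero $p\in R_D$ equals $1$ on at least a $2^{-D}$ fraction of points.

**(F2)** We have $p\in R_D$ if and only if $p$ sums to zero over every parallelepiped of dimension $D+1$. In that case $p(x)=\sum_{I\ne\varnothing}p(x+y_I)$. Evaluating this sum with uniform $y_i$ is called **self-correction**.

**(F3)** If $n>D$, any $p\in R$ has non-zero sum over a uniformly random such parallelepiped with probability $\Omega(\operatorname{dist}(p,R_D))$. This is the test of Alon et al. (2005), as analysed in Bhattacharyya et al. (2010, Theorem 1). They take linearly independent directions, an event of probability at least $1/4$.

**(F4)** For each $\ell$ there is a list $\Gamma_\ell$ of $10\ell$ vectors in $\mathbb F_2^\ell$ such that every non-zero $v$ has $\langle\gamma,v\rangle=1$ for at least a quarter of the $\gamma\in\Gamma_\ell$. This is the Gilbert–Varshamov bound.

## 3 A Rigid Polynomial System

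We now construct equations in far fewer than $n$ unknown polynomials that determine all $n$ variables up to relabelling. Let $A$ be the absolute constant of Proposition 4.1 below, and set
$$
d=40A,\qquad D=8d+8,\qquad S=4d(D+1),\qquad m=\lceil n^{1/d}\rceil,\qquad k=10Sm .
$$
The first three are constants, and $k\le m^2\le n$.

### 3.1 Arrays and Tables

An **array** of order $u$ is a map $X:[m]^u\to R$. It may have too many entries to store, so we store its contractions with $S$ vectors $b^0,\dots,b^{S-1}\in R^m$, called **probes**.

Consider words over the alphabet $[m]\cup\{*_s:s\in[S]\}$. The **open** letter $j\in[m]$ stands for the $j$th unit vector of $R^m$, and $*_s$ stands for $b^s$. A word is **closed** if it has no open letters. A **table** of order $u$ assigns an element of $R$ to each word of length $u$ with at most four open letters. For $u\le4d$ it has $O(m^4)$ entries. The table of an array $X$ is
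$$
\widehat X(\omega)=\sum_{i\in[m]^u}X_i\prod_{t=1}^u\omega_t(i_t).
$$
Write $\omega^{t\to j}$ for $\omega$ with its $t$th letter replaced by $j$. A table $W$ is **consistent** if
$$
W(\omega)=\sum_{j\in[m]}b^s_j\,W(\omega^{t\to j})
$$
whenever $\omega_t=*_s$ and $\omega$ has at most three open letters. The table of any array is consistent.

**Example 3.1.** One probe does not determine an array of order one, since adding $b_1^0$ to $X_0$ and $b_0^0$ to $X_1$ leaves $\sum_j b_j^0X_j$ unchanged. The next lemma shows that no ambiguity of low degree survives all the probes at once.

**Lemma 3.2.** *Suppose that the $Sm$ functions $b^s_j$ are linearly independent linear forms. Let $W$ be a consistent table of order $u\le4d$ with entries in $R_D$.*

*(a) If $W$ vanishes on closed words, then $W=0$.*

*(b) If $u=d$ and the closed entries of $W$ lie in $R_{d+1}$, then $W=\widehat T$ for an array $T$ with entries in $R_1$.*

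*(c) An array of order $d$ with entries in $R_1$ is determined by its table.*

### 3.2 Operations on Arrays

We use three operations. Each gives the closed entries of the new table by equations of degree at most two in the old tables and the probes.

- The **product** $Y=X\otimes X'$ has $\widehat Y(\omega\omega')=\widehat X(\omega)\widehat{X'}(\omega')$.
- A **sum** chooses $j\le4$ index positions and $B\subseteq[m]^j$, and sums those indices over $B$. Then $\widehat Y(\omega)=\sum_{\beta\in B}\widehat X(\omega,\beta)$, with the open letters $\beta$ inserted at the chosen positions.
- A **mask** chooses a position $t$ and $B\subseteq[m]$, and replaces $X_i$ by $0$ when $i_t\notin B$. If $\omega_t=*_s$, then $\widehat Y(\omega)=\sum_{j\in B}b^s_j\widehat X(\omega^{t\to j})$.

Let $T$ be an array of order $d$, and identify its indices with $[m^d]$ through base $m$ digits. A **box** is a set of tuples $(i^1,\dots,i^j)$ of indices defined by conditions $(i^1_t,\dots,i^j_t)\in B_t$ for $t=1,\dots,d$. For $j\le4$, the set $\{i^1<\dots<i^j\}$ is a disjoint union of $O(1)$ boxes: group the tuples by the outcomes of all comparisons between digits in the same position. The same holds for $\{i\ge n\}$.

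We can therefore fix a sequence of $O(1)$ operations, on arrays of order at most $4d$, which produces from $T$:

1. for $j\in\{1,2,4\}$, the sums of $T^{\otimes j}$ over the boxes making up $\{i^1<\dots<i^j\}$;
2. the array $T$ masked to each of the boxes making up $\{i\ge n\}$;
3. the array $(T_i)_{i<m^2}$ of order two, obtained by summing each of the $d-2$ leading digits over $\{0\}$.

### 3.3 The Equations

The **basic unknowns** are:

- functions $a_0,\dots,a_{k-1}$ and the probes $b=(b^s_j)$;
- a table $W$ of order $d$, standing for $\widehat T$, and a table for every other array in the fixed sequence;
- functions $e_1,e_2,e_4,L$, and $L_\gamma,Q_\gamma$ for $\gamma\in\Gamma_k$.

Writing $\Gamma_{Sm}=(\gamma^{(l)})_{l\in[k]}$, we impose the following equations.

**(E1)** $b=\sum_l a_l\gamma^{(l)}$, $\ L=\sum_l a_l$, $\ L_\gamma=\sum_l\gamma_la_l$, and $Q_\gamma=\sum_{l<l'}\gamma_l\gamma_{l'}a_la_{l'}$.

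**(E2)** Every table is consistent, and every table other than $W$ satisfies the equations of the operation that produces it.

**(E3)** Each $e_j$ is the total of the corresponding tables of order zero in item 1. The tables in item 2 are zero. For $l<k$, the table in item 3 equals $a_l$ at the open word spelling $l$.

These equations have degree at most two and no constant terms. Let $v$ be the vector of basic unknowns, of length $\ell=O(m^4)$. As in Arora et al. (1998), we introduce an unknown matrix $U$ and replace each product $v_hv_{h'}$ by $U_{hh'}$. For $\gamma,\gamma'\in\Gamma_\ell$ we also add unknowns with the equations $v_\gamma=\langle\gamma,v\rangle$ and $U_{\gamma\gamma'}=\gamma^{\mathsf T}U\gamma'$.

The system is now linear and homogeneous in $O(m^8)$ unknowns. After padding with zeros, it defines a subspace $\mathcal L\subseteq\mathbb F_2^K$ with $K=m^{10}$. A **solution** is a map $w:\mathbb F_2^n\to\mathcal L$ whose coordinates lie in $R_D$.

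The **canonical solution** $w_*$ takes $T_i=x_i$ for $i<n$, $T_i=0$ for $i\ge n$, $a_l=x_l$ and $U=vv^{\mathsf T}$, and computes everything else from these. Its basic unknowns have degree at most $4d+4$, so it is indeed a solution. So is each relabelling $w_*^\pi(x)=w_*(\pi x)$.

### 3.4 Rigidity

A solution is **valid** if it satisfies the following side conditions for all $x,y$ and all $\gamma,\gamma'$ in the relevant lists.

**(C1)** $U_{\gamma\gamma'}(x)=v_\gamma(x)v_{\gamma'}(x)$.

**(C2)** $L_\gamma(x+y)=L_\gamma(x)+L_\gamma(y)$.

**(C3)** $Q_\gamma(x+y)+Q_\gamma(x)+Q_\gamma(y)+L_\gamma(x)L_\gamma(y)=L_\gamma(x\wedge y)$.

**(C4)** Each closed entry of $W$ sums to zero over every parallelepiped of dimension $d+2$.

**(C5)** $e_j(x)=\binom{|x|}{j}\bmod 2$ for $j\in\{1,2,4\}$.

**(C6)** $L$ depends on at least $0.9k$ variables.

Condition (C6) is only approximate, which is what makes it testable. The error-correcting code in (E1) turns it into exact independence of the probes. Condition (C5) then brings in the following lemma, whose proof uses the weight polarisation familiar from divisible codes (Ward, 1990).

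**Lemma 3.3.** *If $T:\mathbb F_2^n\to\mathbb F_2^n$ is affine and $|T(x)|\equiv|x|\pmod 8$ for all $x$, then $T$ is a permutation of the coordinates.*

**Proposition 3.4 (Rigidity).** *The valid solutions are exactly the $w_*^\pi$ for $\pi\in S_n$, and these $n!$ solutions are distinct.*

## 4 Encoding Solutions as Boolean Functions

### 4.1 A Smooth Locally Testable Code

We need an encoding of $\mathcal L$ that is linear, so that it preserves degrees. Its test must be smooth and must detect errors in every part of the encoding.

**Proposition 4.1.** *There are an absolute integer $A\ge1$ and an absolute $\kappa>0$ such that the following holds for large $K$. Let $\mathcal L\subseteq\mathbb F_2^K$ be a subspace, and let $\Lambda$ be a non-empty list of at most $K$ coordinates, possibly with repeats. Then there are an odd $N\le K^A$ and a linear map $\Pi:\mathcal L\to\mathbb F_2^N$ such that:*

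*(P1) $\Pi(w)$ has weight at least $\kappa N$ whenever $w\ne0$;*

*(P2) a smooth test always accepts words of $\Pi(\mathcal L)$, and rejects any word $z$ with probability at least $\kappa\operatorname{dist}(z,\Pi(\mathcal L))$;*

*(P3) the entries of $\Lambda$ are assigned disjoint sets of at least $\kappa N/|\Lambda|$ positions each, and $\Pi(w)$ equals $w_h$ at the positions assigned to an entry $h$.*

Closely related proof systems appear in Goldreich and Sudan (2006), Goldreich et al. (2015) and Paradise (2020). We include a proof because we need all the properties together. It combines known tools: the sum-check of Lund et al. (1992), the low degree test of Arora et al. (1998), and the set-multilinear encoding of Amireddy et al. (2026b).

The side conditions involve seven families of unknowns: $(v_\gamma)$, $(U_{\gamma\gamma'})$, $(L_\gamma)$, $(Q_\gamma)$, the closed entries of $W$, $(e_1,e_2,e_4)$, and $L$. We form $\Lambda$ by repeating each family until it occupies between $m^9$ and $2m^9$ entries. Proposition 4.1 then gives a code of length $N\le m^{10A}=O(n^{1/4})$.

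### 4.2 The Hamming Weight as an Address

Index the positions of the code by $\alpha\in\mathbb Z/N$, and let $Z_\alpha=\{x:|x|\equiv\alpha\pmod N\}$. Each solution $w$ defines a Boolean function
$$
f_w(x)=\Pi\big(w(x)\big)_{|x|\bmod N}.
$$
On $Z_\alpha$ it agrees with the polynomial $\Pi(w)_\alpha\in R_D$. The function of our main theorem is $f=f_{w_*}$. Since permutations preserve weight, $f^\pi=f_{w_*^\pi}$.

To evaluate the polynomial at address $\alpha$ at a point $x$ of any weight, we use two procedures with access to $g$. Put $r=2^{D+1}-1$.

- $G_\alpha(x)$ draws $y_0,\dots,y_D$ uniformly subject to $x+y_I\in Z_\alpha$ for all $I\ne\varnothing$. It returns $\sum_{I\ne\varnothing}g(x+y_I)$.
- $\mathrm{Eval}_\alpha(x)$ draws $y_0,\dots,y_D$ uniformly with no constraint. It returns $\sum_{I\ne\varnothing}G_\alpha(x+y_I)$.

These make $r$ and $r^2$ queries. Low degree testing on a single weight is studied by Kalai et al. (2024) and Amireddy et al. (2026c). For residue classes of odd modulus a direct Fourier estimate suffices.

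**Lemma 4.2.** *Uniformly in $\alpha$:*

*(a) $Z_\alpha$ has density $(1+o(1))/N$, and $G_\alpha(x)$ is well defined for every $x$.*

*(b) For uniform $x$, $G_\alpha(x)$ is a smooth procedure on $Z_\alpha$. So is $\mathrm{Eval}_\alpha(x)$ for every fixed $x$.*

*(c) If $g$ agrees on $Z_\alpha$ with $p\in R_D$, both procedures always return $p(x)$.*

*(d) A non-zero $p\in R_D$ equals $1$ on an $\Omega(1)$ fraction of $Z_\alpha$.*

By (a) and (b), a smooth procedure on $\mathbb Z/N$ becomes a smooth procedure on the cube when each query $\alpha$ is replaced by $\mathrm{Eval}_\alpha(x)$, however the points $x$ are chosen.

## 5 Testing Isomorphism

The tester has two components. The first checks that $g$ is close to $f_w$ for some solution $w$, and the second checks that $w$ is valid.

### 5.1 The Local Test

**Algorithm 1 (LocalTest).** Run the following four checks, and reject if any fails.

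1. For uniform $\alpha$ and $x$, two independent runs of $G_\alpha(x)$ agree.
2. For uniform $\alpha$, independent runs of $G_\alpha$ sum to zero over a uniformly random parallelepiped of dimension $D+1$.
3. For uniform $x$, we have $g(x)=\mathrm{Eval}_{|x|\bmod N}(x)$.
4. For uniform $x$, the test of (P2) accepts when each query $\alpha$ is answered by $\mathrm{Eval}_\alpha(x)$.

**Proposition 5.1.** *LocalTest is smooth and always accepts $f_w$ for every solution $w$. There are constants $\eta_0,C>0$ such that, if it rejects $g$ with probability $\eta\le\eta_0$, then $\operatorname{dist}(g,f_w)\le C\eta$ for some solution $w$.*

### 5.2 Testing the Side Conditions

To **read** a listed unknown at a point $x$, choose a random occurrence of it in $\Lambda$ and a random position $\alpha$ assigned to that occurrence, and run $\mathrm{Eval}_\alpha(x)$.

**Algorithm 2 (SideTest).**

1. Check each identity in (C1)–(C5) a large constant number of times, with uniform points and uniform $\gamma,\gamma'$. Reject if any check fails.
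2. Read $L$ at a large constant number of independent points whose coordinates are independent $\mathrm{Bernoulli}(1/k)$ variables. Accept if the fraction of ones exceeds $0.425$, and otherwise reject.

**Proposition 5.2.** *SideTest is smooth. For a solution $w$, it accepts $f_w$ with probability at least $0.99$ if $w$ is valid, and rejects $f_w$ with probability at least $0.99$ otherwise.*

### 5.3 Theoretical Properties of the Tester

The full tester runs LocalTest $\Theta(1/\varepsilon)$ times and SideTest once, and accepts if every run accepts.

**Theorem 5.3.** *There is an absolute constant $c>0$ such that, for all large $n$, the function $f:\{0,1\}^n\to\{0,1\}$ of section 4.2 has the following properties.*

*(1) $\operatorname{dist}(f,f^\pi)\ge c$ for every non-identity $\pi\in S_n$. Hence $f$ is at distance at least $c/2$ from every function with a non-trivial symmetry.*

*(2) For every $\varepsilon\in(0,1]$ there is a non-adaptive algorithm making $O(1/\varepsilon)$ queries to $g$ which, with probability at least $0.9$, accepts if $\operatorname{dist}_{\rm iso}(g,f)\le c\varepsilon$ and rejects if $\operatorname{dist}_{\rm iso}(g,f)\ge\varepsilon$.*

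Such functions also occur next to some of the hardest instances of the problem.

**Proposition 5.4.** *Fix $\delta>0$. For all large $n$ and every $j\le n$, there is a function within distance $\delta$ of the parity $x_0+\dots+x_{j-1}$ that satisfies both conclusions of Theorem 5.3, with constants depending only on $\delta$.*

## 6 Discussion

We have shown that constant-query tolerant isomorphism testing is compatible with the complete absence of approximate symmetry. Any characterisation of the testable functions must therefore involve more than their symmetry groups, in contrast with dense graphs and hypergraphs.

The main limitation is that the tolerance is a constant ratio. We do not estimate $\operatorname{dist}_{\rm iso}(g,f)$ to arbitrary additive accuracy, and whether that stronger requirement forces partial symmetry remains open. Our tester also has two-sided error, which enters on exact relabellings only through (C6).

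Another limitation is that the constants are very large and the function is built for the purpose. Partial symmetry may still characterise testability within natural classes such as monotone functions.

## A Proofs

### A.1 Proofs in Section 3

**Proof of Lemma 3.2.** Extend the $b^s_j$ to a basis of the linear forms, and write all functions as multilinear polynomials in these coordinates. This does not change degrees. Let $\rho_{s,j}$ substitute the $j$th unit vector for $b^s$. These maps are ring homomorphisms that do not raise degree, and those with different $s$ commute. Write $\rho_{I,j}=\prod_{s\in I}\rho_{s,j}$.

Split $[S]$ into groups $\Sigma_1,\dots,\Sigma_{4d}$ of size $D+1$. A monomial of degree at most $D$ avoids some probe of $\Sigma_t$, so $\prod_{s\in\Sigma_t}(1+\rho_{s,j})$ annihilates $R_D$. Hence, if $Y_j\in R_D$ for all $j$ and $\phi_s=\sum_jb^s_jY_j$, then
$$
Y_j=\sum_{\varnothing\ne I\subseteq\Sigma_t}\rho_{I,j}Y_j=\sum_{\varnothing\ne I\subseteq\Sigma_t}\rho_{I,j}\,\phi_{\min I}. \tag{A.1}
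$$
In particular, if $\phi_s=0$ for all $s\in\Sigma_t$, then every $Y_j$ is zero.

(a) Call a closed word *diagonal* if, for each $t$, its $t$th letter comes from $\Sigma_t$. We show that vanishing on diagonal words already implies $W=0$.

Fix all letters except the $t$th, with at most three of them open. If $W$ vanishes when the $t$th letter ranges over $\Sigma_t$, then consistency and (A.1) show that it vanishes when that letter is open. By consistency it then vanishes for every choice of that letter. Applying this for $t=1,\dots,u$ shows that $W$ vanishes on all closed words. Applying it again, by induction on the number of open letters, gives $W=0$.

(b) Consider families of functions with $d$ indices, where the $t$th index ranges over either $[m]$ or $\Sigma_t$. Let $\mathcal E_t$ act on the $t$th index by $(Y_j)\mapsto(\phi_s)$. Let $\mathcal D_t$ act on it by the last expression in (A.1). Then $\mathcal D_t\mathcal E_t$ is the identity on families with entries in $R_D$. Operators with different $t$ commute, because substitutions from one group fix the probes of the other groups.

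Let $\Phi$ be the restriction of $W$ to diagonal words. By consistency, $\Phi$ is the image under $\mathcal E_t$ of a family with entries in $R_D$. Thus $\mathcal E_t\mathcal D_t\Phi=\Phi$ for every $t$, and so
$$
\Phi=\mathcal E_1\cdots\mathcal E_d\,T,\qquad\text{where }T=\mathcal D_1\cdots\mathcal D_d\,\Phi .
$$
The entries of $T$ have degree at most $d+1$, so those of $\widehat T$ have degree at most $2d+1\le D$. The consistent table $W-\widehat T$ vanishes on diagonal words, and therefore $W=\widehat T$.

If $T\ne0$, let $M$ be a monomial of the largest degree $e$ occurring in any entry of $T$, say in $T_i$. Since $e\le D$, we can choose $s_t\in\Sigma_t$ such that $M$ avoids $b^{s_t}$. Consider the coefficient of $M\prod_tb^{s_t}_{i_t}$ in $\widehat T(*_{s_1}\cdots*_{s_d})$. A monomial $M'$ of $T_{i'}$ contributes only if $i'=i$ and $M$ divides $M'$, which forces $M'=M$. The coefficient is therefore $1$. Hence $e+d\le d+1$, so $e\le1$.

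(c) If $T$ has entries in $R_1$, applying $\mathcal D_1,\dots,\mathcal D_d$ in turn to $\mathcal E_1\cdots\mathcal E_dT$ recovers $T$, since all intermediate entries lie in $R_D$. ∎

**Proof of Lemma 3.3.** Write $T(x)=Jx+s$ with $J$ linear. Put $\|u\|=\sum_i(-1)^{s_i}u_i\in\mathbb Z$, so that $|u+s|=|s|+\|u\|$. Taking $x=0$ gives $|s|\equiv0$, so $\|Jx\|\equiv|x|\pmod 8$. Both $\|\cdot\|$ and $|\cdot|$ satisfy
$$
\|u+v\|=\|u\|+\|v\|-2\|u\wedge v\|,
$$
$$
\|u+v+w\|=\|u\|+\|v\|+\|w\|-2\big(\|u\wedge v\|+\|u\wedge w\|+\|v\wedge w\|\big)+4\|u\wedge v\wedge w\| .
$$
The first identity gives $\|Jx\wedge Jy\|\equiv|x\wedge y|\pmod4$. The second then gives $\|Jx\wedge Jy\wedge Jz\|\equiv|x\wedge y\wedge z|\pmod 2$. Over $\mathbb F_2$ we obtain
$$
\langle Jx,Jy\rangle=\langle x,y\rangle,\qquad\langle Jx\wedge Jy,Jz\rangle=\langle x\wedge y,z\rangle=\langle J(x\wedge y),Jz\rangle .
$$
Thus $J$ is invertible and $J(x\wedge y)=Jx\wedge Jy$. The images of the $n$ unit vectors are non-zero with disjoint supports, so $J$ is a permutation matrix. Taking $x$ to be a unit vector now gives $(-1)^{s_i}\equiv1\pmod8$ for every $i$, so $s=0$. ∎

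**Proof of Proposition 3.4.** If the $a_l$ are linear forms and (E1) holds, expanding $Q_\gamma$ shows that the sum of the two sides of (C3) is
$$
\sum_l\gamma_l\big(a_l(x)a_l(y)+a_l(x\wedge y)\big). \tag{A.2}
$$
This vanishes when each $a_l$ is a variable. The other conditions are immediate for $w_*^\pi$, so these solutions are valid.

Conversely, let $w$ be valid. The lists in (F4) span their spaces. Hence (C1) gives $U=vv^{\mathsf T}$, so (E1)–(E3) hold in their original form, and (C2) makes each $a_l$ a linear form. By (C3) and (A.2), $a_l(x\wedge y)=a_l(x)a_l(y)$. Taking distinct unit vectors for $x$ and $y$ shows that each $a_l$ is zero or a single variable.

Suppose that $n_1$ variables occur exactly once among the $a_l$, and $n_2$ occur more than once. Then $n_1+2n_2\le k$, and (C6) gives $n_1+n_2\ge0.9k$. Hence $n_1\ge0.8k$. For non-zero $\theta\in\mathbb F_2^{Sm}$, the sum
$$
\langle\theta,b\rangle=\sum_l\langle\theta,\gamma^{(l)}\rangle a_l
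$$
has at least $k/4$ non-zero coefficients. One of them belongs to a variable that occurs only once, so the sum is non-zero. Thus the $b^s_j$ are linearly independent.

By (C4) and Lemma 3.2(b), $W=\widehat T$ for an array $T$ with entries in $R_1$. The table of every array computed from $T$ has degree at most $4d+4\le D$. By induction along the sequence of operations, each unknown table agrees with the table of the corresponding array on closed words, and hence everywhere by Lemma 3.2(a).

Now (E3) and Lemma 3.2(c) give $T_i=0$ for $i\ge n$. Also $a_l=T_l$ for $l<k$. Regarding $T=(T_i)_{i<n}$ as an affine map, we have
$$
e_j(x)=\sum_{i^1<\dots<i^j}T_{i^1}(x)\cdots T_{i^j}(x)=\binom{|T(x)|}{j}\bmod2 .
$$
By Lucas's theorem, the values for $j=1,2,4$ are the three lowest binary digits of $|T(x)|$. Thus (C5) and Lemma 3.3 give $T(x)=\pi x$ for some $\pi$. This determines the $a_l$, then the probes, and then every other unknown, so $w=w_*^\pi$.

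Finally, if $w_*^\pi=w_*^\sigma$, the two solutions have the same probes and the same table $W$. Lemma 3.2(c) gives $\pi=\sigma$. ∎

### A.2 Proofs in Section 4

We use the low degree test of Arora et al. (1998), in the form stated by Amireddy et al. (2026a).

**Theorem A.1.** *There are absolute $C_1,\delta_1>0$ such that the following holds when $q>C_1\Delta^3$. Let $\phi:\mathbb F_q^\nu\to\mathbb F_q$, and let $p_{\xi,\zeta}$ be a univariate polynomial of degree at most $\Delta$ for each $\xi,\zeta\in\mathbb F_q^\nu$. Suppose that $p_{\xi,\zeta}(\tau)\neq\phi(\xi+\tau\zeta)$ with probability at most $\delta<\delta_1$ over uniform $\xi,\zeta$ and $\tau\in\mathbb F_q^\times$. Then $\phi$ is within distance $4\delta$ of a polynomial of total degree at most $\Delta$.*

For sufficiently small $\delta$ and $q\ge2\Delta$, this extends to vector-valued $\phi$ and $p_{\xi,\zeta}$, with distance $8\delta$. Indeed, each $\langle\lambda,\phi\rangle$ is within $4\delta$ of a polynomial $P_\lambda$. Distinct polynomials of degree at most $\Delta$ are at distance at least $1/2$, so $\lambda\mapsto P_\lambda$ is linear, say $P_\lambda=\langle\lambda,P\rangle$. Wherever $\phi\ne P$, at least half of the $\lambda$ detect the difference. Averaging over $\lambda$ gives the claim.

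**Proof of Proposition 4.1.** The notation in this proof is local to it. Let $\mu$ be the largest integer of the form $2^e-1$ that is at most $\sqrt{\log_2K}$, and set
$$
t=\lceil\log K/\log\mu\rceil,\qquad q=(\mu+1)^{13},\qquad\Delta=\mu^4-1 .
$$
Let $H\subseteq\mathbb F_q^\times$ be the subgroup of order $\mu$, and let $\operatorname{Tr}:\mathbb F_q\to\mathbb F_2$ be the trace. For large $K$ we have $4t\mu\le\Delta$, $q>\max(C_1\Delta^3,6\Delta)$ and $q^{5t+4\mu+1}=K^{O(1)}$.

*Step 1: polynomials.* Pad with zeros so that $\mathcal L\subseteq\mathbb F_2^{H^t}$. Choose a projection onto $\mathcal L$ over $\mathbb F_2$. Let $M(u,z)$ be the polynomial of individual degrees below $\mu$ that agrees with its matrix on $H^t\times H^t$. Consider maps $P=(P_0,\dots,P_t):\mathbb F_q^t\times\mathbb F_q^t\to\mathbb F_q^{t+1}$ satisfying
$$
P_j(u,z)=\sum_{h\in H}P_{j-1}\big(u,(h,z_1,\dots,z_{t-1})\big)\quad(1\le j\le t), \tag{A.3}
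$$
$$
P_0(u,z)=M(u,z)\,P_t(z,u)^2. \tag{A.4}
$$
By (A.3), $P_t(u,z)=\sum_{h\in H^t}P_0(u,h)$ is a function $V(u)$ of $u$ alone. By (A.4),
$$
V(u)=\sum_{h\in H^t}M(u,h)V(h)^2 .
$$
Thus $V$ has individual degrees below $\mu$, and $w=V|_{H^t}$ is the projection of its own coordinatewise square. In particular $w$ lies in the $\mathbb F_q$-span of $\mathcal L$. That span is closed under squaring and is fixed by the projection. So $w$ equals its square, and hence $w\in\mathcal L$.

Conversely, given $w\in\mathcal L$, let $V$ be its extension with individual degrees below $\mu$. Then $P_0(u,z)=M(u,z)V(z)^2$ and (A.3) define a map satisfying (A.4). Hence the maps $P$ correspond $\mathbb F_2$-linearly and bijectively to the $w\in\mathcal L$. They have total degree at most $4t\mu\le\Delta$, and $w_h=P_t(h,0)$.

*Step 2: blocks.* The *point block* of $\sigma\in\mathbb F_q^{t+1}$ is the function $\lambda\mapsto\operatorname{Tr}\langle\lambda,\sigma\rangle$. For $p(\tau)=\sum_{i\le\Delta}p_i\tau^i$ with $p_i\in\mathbb F_q^{t+1}$, write $i=i_1+i_2\mu+i_3\mu^2+i_4\mu^3$ with digits in $[\mu]$. The *line block* of $p$ is
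$$
(\lambda,v^1,\dots,v^4)\mapsto\operatorname{Tr}\sum_i\langle\lambda,p_i\rangle\,v^1_{i_1}v^2_{i_2}v^3_{i_3}v^4_{i_4},\qquad v^s\in\mathbb F_q^\mu .
$$
At $v^s_j=\tau^{j\mu^{s-1}}$ it equals $\operatorname{Tr}\langle\lambda,p(\tau)\rangle$. At $v^1=(1,0,\dots,0)$ and $v^2=v^3=v^4=(1,\dots,1)$ it equals $\operatorname{Tr}\langle\lambda,\sum_{h\in H}p(h)\rangle$. This is because $\sum_{h\in H}h^i$ is $1$ when $\mu$ divides $i$ and $0$ otherwise.

The line blocks are exactly the traces of $\mathbb F_q$-multilinear forms. By non-degeneracy of the trace, they are characterised by nine identities: additivity in each of the five arguments, and invariance under moving a scalar from $\lambda$ to each $v^s$. The point blocks are characterised by additivity. Both kinds have degree at most $5$ over $\mathbb F_2$.

We always read an alleged block by self-correction for degree $5$. Each query is then uniform within the block. The answer differs from that of a nearest genuine block with probability at most $63$ times the distance to it.

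To test an alleged block, run the test (F3) for degree $5$ and check each defining identity at random arguments. Suppose the block has distance $\delta$ from a nearest polynomial $\beta$ of degree at most $5$. The degree test rejects with probability $\Omega(\delta)$. If $\beta$ is not a genuine block, it violates an identity of degree at most $10$ over $\mathbb F_2$. By (F1), that check rejects with probability at least $2^{-10}-O(\delta)$, so the overall rejection probability is $\Omega(1)$. In both cases the rejection probability is at least a constant times the distance to the genuine blocks.

*Step 3: the code.* The encoding of $w$ has five parts:

1. the point block of $P(\xi)$ for every $\xi\in\mathbb F_q^{2t}$;
2. the line block of $P\circ\ell$ for every $\ell(\tau)=\xi+\tau\zeta$;
3. the line block of $P\circ\ell$ for every $\ell(\tau)=(u,(\tau,z_1,\dots,z_{t-1}))$;
4. the line block of $P\circ\ell$ for $\ell(\tau)=(h,0)+\tau\zeta$, for every entry $h$ of $\Lambda$ and every $\zeta$;
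5. the bit $w_h$ for every entry $h$ of $\Lambda$.

For now, give the five parts equal weight when measuring distance. The test makes all of the following checks, with uniform random choices.

- Test a random block in each of parts 1–4.
- For a line $\ell$ from each of parts 2–4, compare the values of $\operatorname{Tr}\langle\lambda,P(\ell(\tau))\rangle$ read from its block and from the point block at $\ell(\tau)$. Take $\tau\in\mathbb F_q$ for part 3 and $\tau\in\mathbb F_q^\times$ otherwise, so that $\ell(\tau)$ is uniform.
- Check the trace of a random $\mathbb F_q$-linear combination of the equations (A.3) at $(u,z)$, using parts 1 and 3.
- Check (A.4) using part 1, in the form $\operatorname{Tr}(\theta P_0(u,z))=\operatorname{Tr}\big(\sqrt{\theta M(u,z)}\,P_t(z,u)\big)$ with $\theta\in\mathbb F_q$.
- Compare a bit of part 5 with $\operatorname{Tr}(\theta_1P_t(h,0))$, read from a random line of part 4 for the same entry. Here $\theta_1$ is a fixed element of trace $1$.

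Codewords always pass, and every query is uniform within its part.

*Step 4: soundness.* Suppose that a word is rejected with probability $\eta$. We may assume that $\eta$ is below a small absolute constant, as otherwise (P2) is trivial. Decode each block to a nearest genuine one. This changes an $O(\eta)$ fraction of the word, and gives a function $\phi$ on points and polynomials $p_\ell$ on lines. All reads agree with the decoded blocks except with probability $O(\eta)$.

A random trace functional detects a non-zero vector with probability $1/2$. Hence $p_\ell(\tau)\ne\phi(\ell(\tau))$ with probability $O(\eta)$ in each of parts 2–4. The vector form of Theorem A.1 gives a polynomial map $P$ of degree at most $\Delta$ within distance $O(\eta)$ of $\phi$. Distinct univariate polynomials of degree at most $\Delta$ differ for at least half of the $\tau$. So $p_\ell=P\circ\ell$ for all but an $O(\eta)$ fraction of the lines in each part.

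It follows that $P$ satisfies (A.3) and (A.4) at all but an $O(\eta)$ fraction of points. These equations have degree at most $3\Delta<q/2$, so they hold everywhere. By Step 1, $P$ comes from some $w\in\mathcal L$. The last check shows that part 5 agrees with $w$ apart from an $O(\eta)$ fraction of bits. Thus the word is within $O(\eta)$ of the encoding of $w$.

*Step 5: equalising the weights.* The length of each part divides $N_0=|\Lambda|q^{5t+4\mu+1}$. Repeat each part until its length is $N_0$. The test now reads a random copy of each bit it needs. It also compares two random copies of a random bit in each part. If this test rejects with probability $\eta$, then all but an $O(\eta)$ fraction of the copies agree with their majority value. The majority word therefore fails the earlier test with probability $O(\eta)$, and Step 4 applies.

If $5N_0$ is even, append a position that is always $0$ and check it with probability $1/N$. This gives an odd $N=K^{O(1)}$ and proves (P2). Part 5 gives (P3). If $w\ne0$, then $P$ is non-zero at half or more of the points, so at least a quarter of part 1 is non-zero. This gives (P1). ∎

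**Proof of Lemma 4.2.** Let $\mathcal I$ be any family of non-empty subsets of $[D+1]$. We claim that, uniformly in $x$ and $\alpha$,
$$
\mathbb P_y\big(x+y_I\in Z_\alpha\text{ for all }I\in\mathcal I\big)=(1+o(1))N^{-|\mathcal I|}. \tag{A.5}
$$
Expand the indicator in characters of $(\mathbb Z/N)^{\mathcal I}$. The expectation for a frequency $\xi$ factors over the $n$ coordinates. Coordinate $i$ contributes the mean of $\exp(2\pi\sqrt{-1}\,\psi(s)/N)$ over $s\in\mathbb F_2^{D+1}$, where
$$
\psi(s)=\sum_{I\in\mathcal I}\xi_I\,\frac{1-(-1)^{x_i+s_I}}{2}.
$$
If $\xi_I\ne0$, then $\sum_s\psi(s)(-1)^{s_I}=\pm2^D\xi_I$ is non-zero modulo the odd number $N$. So $\psi$ is not constant modulo $N$, and the factor has modulus at most $1-\Omega(N^{-2})$. Since $N=O(n^{1/4})$, the non-zero frequencies contribute a relative error of at most $N^r\exp(-\Omega(\sqrt n))=o(1)$. This proves (A.5), and hence (a).

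For (b), fix $I\neq\varnothing$ and $u\in Z_\alpha$. For unconditioned uniform $x$ and $y$, the point $x+y_I$ is uniform and independent of $y$. By (A.5), the probability that the query of $G_\alpha(x)$ indexed by $I$ equals $u$ is therefore
$$
(1+o(1))\,N^r\,2^{-n}\,\mathbb P_y\big(u+y_{I\triangle J}\in Z_\alpha\text{ for all }J\ne\varnothing,I\big).
$$
The sets $I\triangle J$ are $r-1$ distinct non-empty sets. So this equals $(1+o(1))N2^{-n}=(1+o(1))/|Z_\alpha|$. The procedure $\mathrm{Eval}_\alpha(x)$ calls $G_\alpha$ only at uniform points, so it is smooth too.

Part (c) follows from (F2). For (d), run $G_\alpha(x)$ on $g=p$ with uniform $x$. By (c) and (F1) it returns $1$, and so queries a point where $p=1$, with probability at least $2^{-D}$. Smoothness gives the claim. ∎

### A.3 Proofs in Section 5

**Proof of Proposition 5.1.** Smoothness and the acceptance of $f_w$ follow from Lemma 4.2 and (P2).

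Suppose that $g$ is rejected with probability $\eta$. Let $\bar G_\alpha(x)$ be a most likely output of $G_\alpha(x)$. By check 1, the two differ with probability at most $\eta$ for uniform $\alpha$ and $x$. By check 2, $\bar G_\alpha$ fails the parallelepiped test with average probability $O(\eta)$. Thus (F3) gives polynomials $p_\alpha\in R_D$ such that
$$
\theta_\alpha=\mathbb P\big(G_\alpha(x)\ne p_\alpha(x)\big)\qquad\text{has average }O(\eta)\text{ over }\alpha .
$$
For every fixed $x$, (F2) shows that $\mathrm{Eval}_\alpha(x)\neq p_\alpha(x)$ with probability at most $r\theta_\alpha$. Check 3 and Lemma 4.2(a) now give
$$
\mathbb P_x\big(g(x)\ne p_{|x|\bmod N}(x)\big)=O(\eta). \tag{A.6}
$$

Write $p(x)=(p_\alpha(x))_\alpha$ and $\mathcal C=\Pi(\mathcal L)$. The test of (P2) is smooth, so check 4 receives the true symbols of $p(x)$ except with probability $O(\eta)$. Hence
$$
\eta'=\mathbb E_x\operatorname{dist}(p(x),\mathcal C)=O(\eta).
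$$
We have $p(x)=\sum_{I\ne\varnothing}p(x+y_I)$, and distance to the linear code $\mathcal C$ is subadditive. Averaging over $y$ gives $\operatorname{dist}(p(x),\mathcal C)\le r\eta'$ for *every* $x$.

Choose $w(x)\in\mathcal L$ such that $\Pi(w(x))$ is a nearest codeword to $p(x)$. Over any parallelepiped of dimension $D+1$, the words $p$ sum to zero. So the words $\Pi(w)$ sum to a codeword of relative weight at most $(r+1)r\eta'$. This is below $\kappa$ when $\eta_0$ is small enough, so by (P1) the values of $w$ sum to zero. By (F2), $w$ is a solution.

Each $p_\alpha-\Pi(w)_\alpha$ lies in $R_D$, and these functions have average density $\eta'$. By (F1), at most a $2^D\eta'$ fraction of them are non-zero. Together with (A.6) and Lemma 4.2(a), this gives $\operatorname{dist}(g,f_w)=O(\eta)$. ∎

**Proof of Proposition 5.2.** Each read concerns either a uniform member of one of the seven families or a member of a family of constant size. Each family occupies a constant fraction of $\Lambda$, so (P3) and Lemma 4.2 give smoothness. On $f_w$ every read returns the true value of the unknown.

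If $L$ is a linear form in exactly $j$ variables, then in step 2
$$
\mathbb P(L(x)=1)=\tfrac12\big(1-(1-2/k)^j\big).
$$
For large $k$ this exceeds $0.43$ when $j=k$, and is below $0.42$ when $j<0.9k$. A valid solution passes step 1 always, and has $j=k$ by Proposition 3.4. It is therefore accepted with probability at least $0.99$ when enough samples are taken.

If $w$ is not valid, consider the first condition that fails. We use (F1) and (F4).

- For (C1), the matrix $U-vv^{\mathsf T}$ is non-zero at a fraction at least $2^{-2D}$ of points. At each such point, at least $1/16$ of the pairs $\gamma,\gamma'$ detect this.
- For (C2), the vector $(a_l(x+y)+a_l(x)+a_l(y))_l$ is non-zero with probability at least $2^{-D}$. A quarter or more of the $\gamma$ detect this.
- For (C3), the earlier conditions hold, so the discrepancy is (A.2). It is non-zero with probability at least $1/16$.
- For (C4) and (C5), the discrepancy is a non-zero polynomial of degree at most $D$.
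- For (C6), $L$ is a linear form with $j<0.9k$, which step 2 detects.

In each case a constant number of repetitions gives rejection probability at least $0.99$. ∎

**Proof of Theorem 5.3.** (1) Let $\pi$ be a non-identity permutation. By Proposition 3.4, $w_*-w_*^\pi$ is non-zero at some point. By (P1), at least $\kappa N$ of the polynomials $\Pi(w_*-w_*^\pi)_\alpha\in R_D$ are non-zero. The function $f-f^\pi$ agrees with the $\alpha$th of these on $Z_\alpha$. Parts (a) and (d) of Lemma 4.2 give $\operatorname{dist}(f,f^\pi)=\Omega(1)$. If $h=h^\pi$, then $\operatorname{dist}(f,f^\pi)\le2\operatorname{dist}(f,h)$, which gives the second statement.

(2) Take $\eta_0$ and $C$ from Proposition 5.1. By smoothness there is a constant $\eta_1\le\eta_0$ such that changing the input on a $C\eta_1$ fraction of points changes the acceptance probability of SideTest by at most $0.01$. Put $\eta_*=\min(\eta_1,\varepsilon/2C)$. Run LocalTest $\lceil5/\eta_*\rceil$ times and SideTest once. This makes $O(1/\varepsilon)$ non-adaptive queries.

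Suppose that $\operatorname{dist}(g,f^\pi)\le c\varepsilon$. The algorithm accepts $f^\pi$ with probability at least $0.99$. By smoothness it queries a point where $g\ne f^\pi$ with probability $O(1/\varepsilon)\cdot c\varepsilon$. This is below $0.09$ for a small enough absolute constant $c$.

Suppose instead that $\operatorname{dist}_{\rm iso}(g,f)\ge\varepsilon$. If LocalTest rejects $g$ with probability above $\eta_*$, then some run rejects with probability at least $1-e^{-5}$. Otherwise Proposition 5.1 gives a solution $w$ with $\operatorname{dist}(g,f_w)\le C\eta_*<\varepsilon$. Then $w$ is not any $w_*^\pi$, so it is not valid by Proposition 3.4. SideTest rejects $f_w$ with probability at least $0.99$, and hence rejects $g$ with probability at least $0.98$. ∎

**Proof of Proposition 5.4.** The set $\{i<j\}$ is a disjoint union of $O(1)$ boxes. Add to section 3.2 the operations that sum $T$ over these boxes, and add a basic unknown $\chi$ equal to the total. Include $\chi$ in $\Lambda$ as an eighth family. The proof of Proposition 3.4 is unchanged, and in the canonical solution $\chi=x_0+\dots+x_{j-1}$.

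Append to the code $2\lceil1/\delta\rceil N$ new positions that all hold $\chi$. Let its test also compare a random new position with a random old position assigned to $\chi$. If the extended test rejects with probability $\eta$, the old part is within $O(\eta)$ of some $\Pi(w)$. All but an $O(\eta)$ fraction of the old positions assigned to $\chi$ then hold its value in $w$, and hence so do all but an $O(\eta)$ fraction of the new positions.

The extended code has odd length $O_\delta(n^{1/4})$ and satisfies (P1)–(P3) with constants depending on $\delta$. The proofs above therefore apply to it. The resulting function equals $\chi$ on every weight class with a new address. By Lemma 4.2(a), the remaining classes have total density $(1+o(1))/(2\lceil1/\delta\rceil+1)\le\delta$. ∎
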